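\documentclass{amsart}
\usepackage{amssymb}
\def\bR{\mathbf{R}}
\def\bG{\mathbf{G}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cI{\mathcal{I}}
\def\cA{\mathcal{A}}
\def\om{\omega}
\def\Om{\Omega}
\def\La{\Lambda}
\def\d{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Supp}{\operatorname{supp}}
\newcommand{\Osc}{\operatorname{osc}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[H\"older regularity under the bracket condition]{H\"older regularity for hypoelliptic equations\\ with rough diffusion coefficients\\ and continuous brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35H10, 35B65, 35K65, 35Q84}
\keywords{Hypoellipticity, H\"ormander condition, Nonsmooth vector fields, Kinetic equations, De Giorgi method}

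\begin{abstract}
We study the equation $X_0f=\sum X_i(a_{ij}X_jf)+g$, where the matrix $(a_{ij})$ is only measurable, bounded and coercive. If the brackets of the vector fields $X_0,\dots,X_m$ span the whole space, then weak solutions are H\"older continuous, and nonnegative solutions of the homogeneous equation obey a Harnack inequality. The fields need only be differentiable enough for these brackets to be continuous. For smooth fields, the bracket condition is also necessary. As an application, we treat kinetic Fokker-Planck equations with degenerate transport operators $\d_t+b\cdot\nabla_x$.
\end{abstract}

\maketitle

\section{The Equation}

De Giorgi \cite{DG}, Nash \cite{Nash} and Moser \cite{Moser} showed that elliptic and parabolic equations in divergence form have H\"older continuous solutions, however irregular their coefficients are. H\"ormander \cite{Ho} showed that, for smooth coefficients, ellipticity can be traded for a condition on Lie brackets. The two theories meet in the kinetic equation
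\begin{equation}\label{FP}
(\d_t+b\cdot\nabla_x)f=\Div_v(A(t,x,v)\nabla_vf)+g,\qquad x\in\bR^d,\ v\in\bR^N .
\end{equation}
Golse and Vasseur \cite{GV} proved that its solutions are H\"older continuous when $b=v$, $g$ is bounded, and $A$ is measurable and uniformly elliptic. We shall keep nothing of the structure of \eqref{FP} but the bracket condition, and only the differentiability needed to state that condition.

Let $X=(X_0,\dots,X_m)$, $m\ge1$, be real vector fields on an open set $\Om\subset\bR^n$, with weights $\nu_0=2$ and $\nu_1=\dots=\nu_m=1$. For a word $I=(i_1,\dots,i_l)$, set $X_I=[X_{i_1},[X_{i_2},\dots,X_{i_l}]]$ and $|I|=\nu_{i_1}+\dots+\nu_{i_l}$. Our assumption is that, for some integer $s\ge3$,
\begin{equation}\label{H}\tag{H}
X_i\in C^{s-\nu_i}(\Om),\qquad\operatorname{span}\{X_I(z):|I|\le s\}=\bR^n\quad\hbox{for all }z\in\Om .
\end{equation}
The bracket $X_I$ involves at most $|I|-\nu_i$ derivatives of $X_i$. Thus the first half of \eqref{H} is what makes the brackets in the second half continuous. Let $Q$ be the least integer such that, at every point, these brackets contain a basis of total weight at most $Q$. For \eqref{FP} with $b=v$, one has $s=3$ and $Q=4N+2$.

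Write $\nabla_Xf=(X_1f,\dots,X_mf)$ and $\Div_XF=\sum_{i=1}^mX_iF_i$, and set
$$
\cL f=X_0f-\Div_X(A\nabla_Xf)-c\cdot\nabla_Xf .
$$
The matrix $A$, which need not be symmetric, and the vector $c$ are measurable, and
\begin{equation}\label{CondA}
A\xi\cdot\xi\ge\La^{-1}|\xi|^2,\qquad|A|\le\La,\qquad|c|\le\La .
\end{equation}
The term in $c$ allows one to replace $\Div_X$ with $-\nabla_X^*$. Solutions, and subsolutions of $\cL f=0$, are understood in the sense of distributions, with only $f,\nabla_Xf\in L^2_{loc}$.

Section 2 bounds subsolutions, by means of a hypoelliptic estimate in $L^1$ valid under \eqref{H}. Section 3 opens with the main result, Theorem \ref{T-Holder}: solutions are H\"older continuous for source terms in $L^q$, $q>Q/2$. Section 4 contains the Harnack inequality. Section 5 shows that the bracket condition is necessary for smooth fields, and returns to \eqref{FP}.

For $b=v$ and for Kolmogorov operators with linear drift, boundedness and H\"older continuity go back to \cite{PP,WZ}, and the Harnack inequality for \eqref{FP} to \cite{GIMV}. Quantitative proofs are given in \cite{GI,GM,ADGLMR,DMNZ}. Zhu \cite{Zhu} proved H\"older continuity for \eqref{FP} when $d=N$, $b=b(v)$ is $C^1$ with invertible differential, and $q>(1+2N)^2$. Under the weaker nondegeneracy condition of the averaging lemmas, he obtained boundedness only. Two works on general H\"ormander fields with drift are closest to ours. Dietert and Hirsch \cite{DH} derive a supremum bound and a weak Harnack inequality for smooth fields from estimates assumed on the smooth problem, and announce an application of the Rothschild-Stein theory. The preprint of Citti, Manfredini and Sire \cite{CMS} states H\"older continuity for smooth fields, together with a Harnack inequality described there as non-uniform. We use neither work, and we claim no priority for H\"older continuity in the smooth case. The main novelty here is that H\"older continuity, with the critical range of source terms, and a Harnack inequality uniform over all nonnegative solutions hold under \eqref{H} alone.

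Several of our tools are borrowed. Lifting to a free nilpotent group is due to Rothschild and Stein \cite{RS} (see also \cite{Go}). It was adapted through Taylor polynomials to fields with H\"older continuous brackets in \cite{BBP}. Errors are absorbed in a Euclidean modulus of continuity, in the spirit of \cite{Ho}. Our averages are related to the kinetic mollification of \cite{DMNZ}. The logarithmic transform is used as in \cite{Moser,WZ,GI}, and is combined with a compactness argument as in \cite{GV}. Because of the latter, the H\"older exponent is not explicit.

\section{The Local $L^\infty$ Estimate}

On a given open set, write $\|X\|=\sum_i\|X_i\|_{C^{s-\nu_i}}$. A constant is called \emph{stable} if it can be chosen to be the same for all $A,c$ satisfying \eqref{CondA} and all systems $X'$ with $\|X'-X\|$ small enough.

\begin{Thm}\label{T-Bound}
Assume \eqref{H}. Let $O\Subset\Om$ be open and $K\subset O$ compact. There is a stable constant $C$ such that $\cL f\le0$ on $O$ implies $f\le C\|f_+\|_{L^2(O)}$ a.e. on $K$.
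\end{Thm}

\subsection{The Energy Inequality}

For $\zeta\in C_c^\infty(B(0,1))$, set $\zeta_h=h^{-n}\zeta(\cdot/h)$. Fix such a function $\rho\ge0$ with integral $1$. We recall Friedrichs' lemma: if $V$ is a $C^1$ vector field and $u\in L^p$, $1\le p<\infty$, then $V(u*\zeta_h)-(Vu)*\zeta_h$ is bounded in $L^p_{loc}$ by $C_\zeta\|V\|_{C^1}\|u\|_{L^p}$, and tends to $0$ there as $h\to0$.

Let $\cL f\le0$, and let $\chi\in C^2$ be nondecreasing, with $\chi''$ bounded. Mollify the inequality, multiply it by $\chi'(f*\rho_h)$ and let $h\to0$. Friedrichs' lemma gives
\begin{equation}\label{Chain}
\cL\chi(f)+\chi''(f)A\nabla_Xf\cdot\nabla_Xf\le0 .
\end{equation}
By approximation, $w=(f-k)_+$ satisfies $\cL(w^2)+\frac2\La|\nabla_Xw|^2\le0$ for each $k\in\bR$. Testing with $\eta^2$, where $0\le\eta\le1$ is a cutoff function, we obtain
\begin{equation}\label{Energy}
\int\eta^2|\nabla_Xw|^2\le C\|\eta\|_{C^1}^2\int_{\Supp\eta}w^2 .
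\end{equation}

\subsection{The Zooming Procedure}

Let $\mathfrak g$ be the free Lie algebra on generators $e_0,\dots,e_m$ of weights $\nu_i$, modulo the brackets of weight $>s$. Choose a basis $(e_I)_{I\in\cI}$ of brackets containing the generators. It identifies $\mathfrak g$ with $\bR^D$, and $B_R$ denotes the Euclidean ball of $\bR^D$ centered at $0$. The Campbell-Hausdorff product turns $\bR^D$ into a group $\bG$, with dilations $\delta_ry=(r^{|I|}y_I)_I$. Lebesgue measure is invariant under left and right translations. The left-invariant fields $Y_I$ associated with the $e_I$ form a divergence-free polynomial frame. One has $\delta_r^*Y_i=r^{-\nu_i}Y_i$ and
\begin{equation}\label{Yi}
Y_i(y)=T(y)^{-1}e_i,\qquad T(y)=\int_0^1e^{-t\ad y}\,dt .
\end{equation}
In particular, $Y=(Y_0,\dots,Y_m)$ satisfies \eqref{H}.

Let $X_i^a$ be the Taylor polynomial of $X_i$ of degree $s-\nu_i$ at the point $a$, and let $X_I^a$ be the brackets of these polynomial fields. Then $X_I^a(a)=X_I(a)$ for $|I|\le s$. Hence every $X_J$ with $|J|\le s$ is a linear combination of the $X_I$ with $I\in\cI$ and $|I|=|J|$. Around any point, we can therefore fix concentric balls $U''\Subset U'\Subset U\Subset\Om$ and words $I_1,\dots,I_n\in\cI$ such that
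$$
\inf_U|\det(X_{I_1},\dots,X_{I_n})|>0,\qquad|I_1|+\dots+|I_n|\le Q .
$$
Set
$$
\om(r)=r+\max_i\ \sup\{|\nabla^{s-\nu_i}X_i(z)-\nabla^{s-\nu_i}X_i(z')|:z,z'\in U,\ |z-z'|\le r\}.
$$
Below, constants depend only on $n,m,s,\La$, the three balls, an upper bound for $\|X\|$ and a lower bound for the determinant. We take $0<r\le r_0$, and the only requirement on $r_0$ is that $\om(r_0)$ be smaller than such a constant. Replacing $X$ with $X'$ changes $\om$ by at most $C\|X'-X\|$, so that all these choices are stable.

Denoting by $e^W$ the time-one flow of a field $W$, define
$$
\Psi_z^a(\xi)=e^{\sum_I\xi_IX_I^a}(z),\qquad\Phi_{z,r}^a=\Psi_z^a\circ\delta_r,\qquad\Phi_{z,r}=\Phi^z_{z,r}.
$$
Split $\xi=(\xi',\xi'')$, with $\xi'=(\xi_{I_1},\dots,\xi_{I_n})$. For $a\in U'$ and $|z-a|$ small, the maps $\Psi_z^a$ are bounded in every $C^k$ on a fixed ball around $0$. Shrinking this ball, the maps $\xi'\mapsto\Psi_z^a(\xi',\xi'')$ are uniformly bi-Lipschitz diffeomorphisms. We call this the \emph{slice property}. In particular, for $z\in U'$, the map $\Phi_{z,r}$ is a submersion, and its differential has the right inverse
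\begin{equation}\label{Pi}
\Pi(y)=\delta_r^{-1}\big(\d_{\xi'}\Psi^z_z(\delta_ry)\big)^{-1},\qquad\|\Pi\|_{C^k(B_1)}\le C_kr^{-s}.
\end{equation}

\begin{Lem}\label{L-Lift}
Let $z\in U'$ and $\Phi=\Phi_{z,r}$. There are fields $Z_i=Z_i^{z,r}$ on $B_1$ such that
$$
d\Phi(Z_i)=r^{\nu_i}X_i\circ\Phi,\qquad\|Z-Y\|\le C\om(r),\qquad|d\Phi(Y_i-Z_i)|\le C\om(r)r^s,
$$
and $Z_i^{z,\lambda r}=\lambda^{\nu_i}\delta_\lambda^*Z_i^{z,r}$ for $0<\lambda\le1$.
\end{Lem}

\begin{proof}
Set $E_i=d\Phi(Y_i)-r^{\nu_i}X_i\circ\Phi$ and $Z_i=Y_i-\Pi E_i$. The two identities hold by construction. By \eqref{Pi}, it remains to prove that
\begin{equation}\label{Ei}
\|E_i\|_{C^{s-\nu_i}(B_1)}\le C\om(r)r^s .
\end{equation}
Define a linear map $\pi$ on $\mathfrak g$ by $\pi e_I=r^{|I|}X_I^z$. Brackets of weight at most $s$ obey the relations of $\mathfrak g$, and the other ones carry a factor $r^{s+1}$. Hence $[\pi y,\pi y']=\pi[y,y']+O(r^{s+1})$. For smooth fields $V,W$, one has
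\begin{equation}\label{Var}
\frac{d}{d\tau}e^{W+\tau V}(z)\Big|_{\tau=0}=\int_0^1\big((e^{tW})_*V\big)(e^W(z))\,dt,\qquad\frac d{dt}(e^{tW})_*V=-(e^{tW})_*[W,V].
\end{equation}
Take $W=\pi y=O(r)$ and $V=\pi y'$, and expand in $t$ to order $s$ with integral remainder. This gives
$$
d\Phi(y)y'=\big(\pi T(y)y'\big)(\Phi(y))+O(r^{s+1}),
$$
where the remainder is estimated in every $C^k(B_1)$. By \eqref{Yi},
$$
d\Phi(Y_i)=r^{\nu_i}X_i^z\circ\Phi+O(r^{s+1}).
$$
Finally, $(\Phi-z)/r$ is bounded in every $C^k(B_1)$. On bounded sets, the function $x\mapsto(X_i-X_i^z)(z+rx)$ is $O(\om(r)r^{s-\nu_i})$ in $C^{s-\nu_i}$. Composing these two maps proves \eqref{Ei}.
\end{proof}

Pull-back by a smooth submersion is continuous on distributions and on $L^1_{loc}$. Hence $Z_i(u\circ\Phi)=r^{\nu_i}(X_iu)\circ\Phi$ for all $u\in L^1_{loc}$. If $\cL f=g+\Div_XH$, it follows that
\begin{equation}\label{Zoom}
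\cL^{z,r}(f\circ\Phi)=r^2g\circ\Phi+\Div_Z(rH\circ\Phi)\quad\hbox{on }B_1 .
\end{equation}
Here $\cL^{z,r}$ is built from $Z^{z,r}$, $A\circ\Phi$ and $rc\circ\Phi$, and satisfies \eqref{CondA}.

\subsection{The Averaging Operators}

Fix $0\le\phi\in C_c^\infty(B_1)$ with integral $1$, and set
$$
S_ru(z)=\int\phi\,(u\circ\Phi_{z,r})\,dy,\qquad M_ru(z)=\int_{B_1}|u\circ\Phi_{z,r}|\,dy .
$$

\begin{Lem}\label{L-Av}
There is $c_0>0$ such that the following holds for $z,z',a,a'\in U'$.

\noindent(a) One has $\Phi_{z,r}(B_3)\subset B(z,Cr)$. If $B(y,t)\subset B_1$, then $\Phi_{z,r}(B(y,t))$ contains $B(\Phi_{z,r}(y),c_0tr^s)$.

\noindent(b) If $|a-z|\le r$, $|a'-z|\le r$ and $|z-z'|\le c_0r^s$, then
$$
\int_{B_1}|u\circ\Phi^{a'}_{z',r}|\,dy\le C\int_{B_3}|u\circ\Phi^a_{z,r}|\,dy .
$$
(c) One has $M_ru(z)\le Cr^{-Q}\|u\|_{L^1(U)}$ and $\|M_ru\|_{L^1(U')}\le C\|u\|_{L^1(U)}$.
\end{Lem}

\begin{proof}
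Statement (a) and the first bound in (c) follow from the slice property.

On $B(z,Cr)$, the derivatives of order $j\le s-\nu_i$ of $X_i^a-X_i^{a'}$ are $O(\om(r)r^{s-\nu_i-j})$. Therefore $X_I^a-X_I^{a'}=O(\om(r)r^{s-|I|})$ there, and Gronwall's lemma yields
$$
|\Phi^{a'}_{z',r}-\Phi^a_{z,r}|\le C(c_0+\om(r))r^s\quad\hbox{on }B_3 .
$$
Fix $y''$ with $|y''|<1$. By the slice property, if $c_0$ and $\om(r)$ are small, the image of $\{|y'|<1\}$ under $\Phi^{a'}_{z',r}(\cdot,y'')$ lies in the image of $\{|y'|<2\}$ under $\Phi^a_{z,r}(\cdot,y'')$. These two maps have comparable Jacobians. Changing variables and integrating in $y''$ proves (b).

Cover $U'$ by balls $B(a,r)$ with $r$-separated centers in $U'$. For $z\in B(a,r)\cap U'$, (b) gives $M_ru(z)\le C\int_{B_3}|u\circ\Phi^a_{z,r}|\,dy$. For fixed $a$ and $y$, the map $z\mapsto\Phi^a_{z,r}(y)$ is the flow of a field of size $O(r)$ in $C^1$. Hence the integral of $M_ru$ over $B(a,r)\cap U'$ is at most $C\int_{B(a,Cr)}|u|$. Summing over $a$ completes the proof.
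\end{proof}

By (c) and density, $S_ru\to u$ in $L^1(U')$ as $r\to0$, for all $u\in L^1(U)$.

\subsection{A Hypoelliptic Estimate in $L^1$}

For $w$ with compact support in $U'$, define
\begin{align*}
\cN(w)&=\|w\|_{L^1}+\|\nabla_Xw\|_{L^1}+\inf\{\|F\|_{L^1}+\|G\|_{L^1}:X_0w=\Div_XF+G\},\\
[w]&=\sup_{0<h\le r_0^s}h^{-1/s}\big(\|w-w*\rho_h\|_{L^1}+h\|\nabla(w*\rho_h)\|_{L^1}\big).
\end{align*}
The norms are taken on $U$, and $\nabla$ is the full Euclidean gradient.

\begin{Prop}\label{P-Hypo}
If $\om(r_0)$ is small enough, then $[w]\le C\cN(w)$ for all $w\in C_c^\infty(U'')$.
\end{Prop}

The proof sums over dyadic scales, each of which produces an error of relative size $\om(r)$. These errors need not be summable. The point is that they can be measured by $[w]$, and then absorbed.

\begin{proof}
\emph{Step 1: one scale.} Let $u\in C_c^\infty(U')$, with $X_0u=\Div_XF+G$. Put $u^\flat=u*\rho_{r^s}$ and $u^\sharp=u-u^\flat$. Fix $z\in U'$, and write $\Phi=\Phi_{z,r}$. We claim that every smooth vector field $V$ with compact support in $B_1$ satisfies
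\begin{equation}\label{OneScale}
\Big|\int V(u\circ\Phi)\,dy\Big|\le C\|V\|_{C^s}M_r\Big(r|\nabla_Xu|+r|F|+r^2|G|+\om(r)\big(|u^\sharp|+r^s|\nabla u^\flat|\big)\Big)(z).
\end{equation}
Write $V=\sum v_IY_I$, so that $\Div V=\sum Y_Iv_I$. Expanding the brackets gives $\Div V=\sum_{i=0}^mY_i\psi_i$, with $\psi_i\in C_c^\infty(B_1)$ and $\|\psi_i\|_{C^1}\le C\|V\|_{C^s}$. Thus
$$
\int V(u\circ\Phi)=\sum_{i=0}^m\int\psi_i\Big(Z_i(u\circ\Phi)+(Y_i-Z_i)(u^\flat\circ\Phi)+(Y_i-Z_i)(u^\sharp\circ\Phi)\Big).
$$
For $i\ge1$, one has $Z_i(u\circ\Phi)=r(X_iu)\circ\Phi$. For $i=0$, one has $Z_0(u\circ\Phi)=\Div_Z(rF\circ\Phi)+r^2G\circ\Phi$, and we integrate the divergence by parts. By Lemma \ref{L-Lift}, the term with $u^\flat$ is at most $C\om(r)r^s|\psi_i|\,|\nabla u^\flat|\circ\Phi$. In the term with $u^\sharp$, we integrate by parts and use $\|Y_i-Z_i\|_{C^1}\le C\om(r)$. This proves \eqref{OneScale}.

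\emph{Step 2: two choices of $V$.} Set $\cN^*(u)=\cN(u)+\om(r_0)[u]$. By Lemma \ref{L-Av}(c), and after optimizing in $F,G$, the integral over $U'$ of the right-hand side of \eqref{OneScale} is at most $C\|V\|_{C^s}r\cN^*(u)$.

Let $\phi'$ be the density of the image of $\phi\,dy$ under $\delta_{1/2}$. Since $\phi-\phi'$ has integral zero, it is the divergence of a fixed test field $V$ on $B_1$. For this field, the integral in \eqref{OneScale} is $S_{r/2}u(z)-S_ru(z)$. Next, take $V=r^s\phi\,\Pi\mathbf e_k$, where $(\mathbf e_k)$ is the canonical basis of $\bR^n$. This field is bounded in $C^s$ by \eqref{Pi}, and the integral is now $S_r(r^s\d_ku)(z)$. Summing the first estimate over the radii $2^{-j}r$, we arrive at
\begin{equation}\label{TwoEst}
\|u-S_ru\|_{L^1(U')}+\|S_r(r^s\d_ku)\|_{L^1(U')}\le Cr\cN^*(u).
\end{equation}

\emph{Step 3: absorption.} Let $h=r^s$ and $\zeta\in C_c^\infty(B(0,1))$. The function $w*\zeta_h$ is supported in $U'$. Friedrichs' lemma gives $\cN(w*\zeta_h)\le C_\zeta\cN(w)$, and $[w*\zeta_h]\le\|\zeta\|_{L^1}[w]$ because convolutions commute. Now set $u=w*(\d_k\zeta)_h=h\,\d_k(w*\zeta_h)$, and write $u=(u-S_ru)+S_ru$ on $U'$. Applying \eqref{TwoEst} to $u$ for the first term, and to $w*\zeta_h$ for the second, we get
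$$
\|w*(\d_k\zeta)_h\|_{L^1}\le C_\zeta h^{1/s}\cN^*(w).
$$
With $\zeta=\rho$, this bounds $h\nabla(w*\rho_h)$. With $\zeta=x_k\rho$, it bounds
$$
w-w*\rho_h=\sum_k\int_0^hw*(\d_k(x_k\rho))_t\,\frac{dt}t .
$$
Therefore $[w]\le C(\cN(w)+\om(r_0)[w])$, with $C$ independent of $r_0$. Since $w$ is smooth, $[w]$ is finite, and it suffices to have $C\om(r_0)\le\frac12$.
\end{proof}

\begin{Cor}\label{C-Sub}
Let $\kappa=1+\frac1{2ns}$. If $u,\nabla_Xu\in L^1_{loc}(U'')$ and $\cL u\le0$, then
$$
[\eta u]+\|\eta u\|_{L^\kappa}\le C\|\eta\|_{C^1}\int_{\Supp\eta}(|u|+|\nabla_Xu|)\quad\hbox{for all }0\le\eta\in C_c^\infty(U''),
$$
with a stable constant $C$.
\end{Cor}

\begin{proof}
Denote by $R$ the right-hand side without the factor $C$. The function $w=\eta u$ satisfies $X_0w=\Div_XF+G-\mu$, where $\mu$ is a nonnegative measure and
$$
F=\eta A\nabla_Xu,\qquad G=uX_0\eta+\eta c\cdot\nabla_Xu-A\nabla_Xu\cdot\nabla_X\eta .
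$$
Testing with the constant $1$ shows that $\mu$ has mass at most $CR$. By Friedrichs' lemma, $\cN(w*\rho_t)\le CR$ for small $t$. Apply Proposition \ref{P-Hypo} and let $t\to0$ to get $[w]\le CR$. Then $w*\rho_{h/2}-w*\rho_h$ is $O(h^{1/s}R)$ in $L^1$ and $O(h^{-n}R)$ in $L^\infty$. By interpolation, its $L^\kappa$ norm is summable over dyadic values of $h$, and this gives the $L^\kappa$ bound.
\end{proof}

\subsection{The Iteration}

We now prove Theorem \ref{T-Bound}. By a covering argument, we may assume that $U\subset O$, and that $K$ is the closed ball concentric with $U''$ and of half its radius. Let $U_k$ be the concentric ball whose radius is $\frac12(1+2^{-k})$ times that of $U''$. Set $w_k=(f-1+2^{-k})_+$ and $V_k=\int_{U_k}w_k^2$. Corollary \ref{C-Sub}, applied to $w_{k+1}^2$, and \eqref{Energy} give $\|w_{k+1}^2\|_{L^\kappa(U_{k+1})}\le C8^kV_k$. On the other hand, $|\{w_{k+1}>0\}\cap U_k|\le4^{k+1}V_k$. By H\"older's inequality,
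$$
V_{k+1}\le C^{k+1}V_k^{2-1/\kappa}.
$$
As $2-1/\kappa>1$, we have $V_k\to0$ whenever $V_0=\|f_+\|^2_{L^2(U'')}$ is smaller than a stable constant. In that case $f\le1$ a.e. on $K$. The theorem follows by homogeneity. \qed

\section{The Local H\"older Continuity}

\begin{Thm}\label{T-Holder}
Assume \eqref{H} and \eqref{CondA}, and let $q\ge2$ satisfy $q>Q/2$. There is $\sigma>0$, depending only on $m$, $s$, $\La$ and $Q/q$, with the following property. If $f\in L^2(\Om)$ is a solution of
$$
\cL f=g+\Div_XH,\qquad g\in L^q(\Om),\quad H\in L^{2q}(\Om),
$$
then, for each compact $K\subset\Om$,
$$
\|f\|_{C^{0,\sigma}(K)}\le C\big(\|f\|_{L^2(\Om)}+\|g\|_{L^q(\Om)}+\|H\|_{L^{2q}(\Om)}\big).
$$
The constant $C$ depends on $A$ and $c$ only through $\La$.
\end{Thm}

After zooming, every system is close to $Y$. We shall reduce the oscillation for such systems, and put the source terms back at the end.

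\subsection{Admissible Paths}

An \emph{admissible path} is a finite concatenation of forward integral curves of the fields $-X_0,\pm X_1,\dots,\pm X_m$. The corresponding composition of flows, with fixed durations, is an \emph{admissible flow}. It is a $C^1$ diffeomorphism, defined on the open set of points whose path stays in the domain. For $Y$, admissible flows are right translations.

A pair $(O',O)$ of nonempty open sets, relatively compact in $B_1\subset\bG$, is \emph{linked} if each point of $O'$ is joined to each point of $O$ by a path in $B_1$ which is admissible for $Y$.

\begin{Lem}\label{L-Link}
There is a linked pair $(O_0',O_0)$ with $0\in O_0'$, and there is a linked pair of the form $(O_1,\delta_{1/2}O_1)$.
\end{Lem}

\begin{proof}
We begin with Krener's argument \cite{Kr}. Suppose that $(t_1,\dots,t_k)\mapsto e^{t_kV_k}\cdots e^{t_1V_1}(0)$ embeds a nonempty bounded open subset of $(0,\infty)^k$, with each $V_j$ among $-Y_0,\pm Y_1,\dots,\pm Y_m$. If $k<D$, one of these fields fails to be tangent to the image at some point, since otherwise all the brackets would be tangent. Following that field for a short time raises $k$ by one. By induction, there is a nonempty open set $O_*$ which is reached from $0$ by admissible paths lying in a fixed bounded set. By left invariance, $y$ is joined to $y'$ whenever $y^{-1}y'\in O_*$.

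Pick $p_*\in O_*$. The equation $\delta_{1/2}p=p\cdot p_*$ has a solution. Indeed, its component of weight $k$ expresses $(2^{-k}-1)$ times the corresponding component of $p$ in terms of $p_*$ and of components of $p$ of lower weight. Take for $O_0'$, $O_0$ and $O_1$ small neighborhoods of $0$, $p_*$ and $p$. Finally, apply a dilation to bring all these sets and paths into $B_{1/2}$.
\end{proof}

\subsection{The Compactness Argument}

\begin{Lem}\label{L-Log}
Let $X$ satisfy \eqref{H} on $\Om$, and let $\|X^j-X\|\to0$. Let $f_j\ge0$ solve $\cL_jf_j=0$, where $\cL_j$ is built on $X^j$ and satisfies \eqref{CondA}. Let $0<\epsilon_j\to0$. Along a subsequence, there is a measurable function $W:\Om\to[0,1]$ such that

\noindent(a) $W\le W\circ\Gamma$ a.e. on the domain of each admissible flow $\Gamma$ of $X$;

\noindent(b) $|\{W=0\}\cap E|\ge\liminf|\{f_j\ge1\}\cap E|$ for each measurable $E\Subset\Om$;

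\noindent(c) if $W=0$ a.e. near a compact set $K$, then $f_j\ge\epsilon_j$ a.e. on $K$ for large $j$.
\end{Lem}

\begin{proof}
The function $\chi_j(t)=\log(1+\frac1{t+\epsilon_j})$ is decreasing on $[0,\infty)$, and satisfies $\chi_j''\ge(\chi_j')^2$. Set $L_j=\chi_j(0)$, which tends to infinity, and $W_j=\chi_j(f_j)/L_j\in[0,1]$. Applying \eqref{Chain} to $-f_j$ gives
$$
\cL_jW_j+\La^{-1}L_j|\nabla_{X^j}W_j|^2\le0 .
$$
Testing with the square of a cutoff function shows that $\nabla_{X^j}W_j=O(L_j^{-1/2})$ in $L^2_{loc}$. By Corollary \ref{C-Sub}, $[\eta W_j]$ is bounded for each cutoff function $\eta$ with small support. Hence a subsequence of $(W_j)$ converges in $L^1_{loc}$, and so in $L^2_{loc}$, to some $W$. This limit satisfies $\nabla_XW=0$ and $X_0W\le0$.

For $V\in\{-X_0,\pm X_1,\dots,\pm X_m\}$, we thus have $VW\ge0$. By Friedrichs' lemma, the negative part of $V(W*\rho_h)$ tends to $0$ in $L^1_{loc}$. Integrating along the flow of $V$ proves (a). Statement (b) holds because $W_j\le1/L_j$ wherever $f_j\ge1$.

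Under the assumption of (c), Theorem \ref{T-Bound} gives $W_j\le\frac12$ a.e. on $K$ for large $j$. Then
$$
1+\frac1{f_j+\epsilon_j}\le\Big(1+\frac1{\epsilon_j}\Big)^{1/2}\le1+\epsilon_j^{-1/2},
$$
so that $f_j\ge\epsilon_j^{1/2}-\epsilon_j\ge\epsilon_j$ once $\epsilon_j\le\frac14$.
\end{proof}

\begin{Lem}\label{L-Pos}
Let $(O',O)$ be linked, $K\subset O'$ compact and $\mu>0$. There is $\theta\in(0,1)$, depending only on these data and on $m,s,\La$, with the following property. Let $\cL$ satisfy \eqref{CondA} and be built on fields $Z$ with $\|Z-Y\|\le\theta$ on $B_1$. If $f\ge0$, $\cL f=0$ on $B_1$ and $|\{f\ge1\}\cap O|\ge\mu$, then $f\ge\theta$ a.e. on $K$.
\end{Lem}

\begin{proof}
Otherwise, take counterexamples with $\theta=\epsilon_j\to0$, and apply Lemma \ref{L-Log} with $X=Y$. Fix $p\in\bG$. Each $y\in O'$ with $yp\in O$ has a neighborhood on which the right translation by $p$ is an admissible flow. By (a), $W(y)\le W(yp)$ for a.e. such $y$. By Fubini's theorem, $W(y)\le W(y')$ for a.e. $(y,y')\in O'\times O$. By (b), $W$ vanishes on a subset of $O$ of positive measure. Hence $W=0$ a.e. on $O'$, and (c) gives a contradiction.
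\end{proof}

\subsection{The Decay of Oscillation}

Choose $\lambda_0\in(0,1)$ so that $K=\delta_{\lambda_0}\overline{B_1}\subset O_0'$, and take $\mu=\frac12|O_0|$ in Lemma \ref{L-Pos}. If $u$ is a solution with $0\le u\le2$, the lemma applies to $u$ or to $2-u$. Therefore every bounded solution on $B_1$, for a system close enough to $Y$, satisfies
$$
\Osc_{\delta_{\lambda_0}B_1}u\le(1-\tfrac\theta2)\Osc_{B_1}u .
$$
By Lemma \ref{L-Lift}, there is $r_1\le r_0$ such that this applies to $\cL^{z,r}$ for all $z\in U'$ and $r\le r_1$. Moreover, if $\cL^{z,r}u=0$, then $\cL^{z,\lambda r}(u\circ\delta_\lambda)=0$. We can thus iterate, starting from the bound on $\delta_{1/2}B_1$ given by Theorem \ref{T-Bound}. Decreasing $r_1$ if necessary, we obtain $\alpha_0=\alpha_0(m,s,\La)>0$ such that
\begin{equation}\label{Decay}
\cL^{z,r}u=0\hbox{ on }B_1\quad\Longrightarrow\quad\Osc_{\delta_\lambda B_1}u\le C\lambda^{\alpha_0}\|u\|_{L^2(B_1)}\quad\hbox{for }0<\lambda\le\tfrac12 .
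\end{equation}

\subsection{Source Terms and End of the Proof}

Let $\mathcal M$ be the sum of the three norms in Theorem \ref{T-Holder}, and let $\beta=1-\frac Q{2q}>0$. Fix $z\in U'$ and $r\le r_1$. Lemma \ref{L-Av}(c), applied to $|g|^q$ and $|H|^{2q}$, yields
$$
\|r^2g\circ\Phi_{z,r}\|_{L^2(B_1)}+\|rH\circ\Phi_{z,r}\|_{L^2(B_1)}\le Cr^\beta\mathcal M .
$$

We first construct a small solution of \eqref{Zoom}. Let $y_1$ be the coordinate along $e_1$, so that $Y_1y_1=1$. For $r_1$ small, $Z_1y_1\ge\frac12$ and $\Div Z_i=O(\om(r))$. Integrating $\varphi^2Z_1y_1$ by parts gives $\|\varphi\|_{L^2}\le C\|Z_1\varphi\|_{L^2}$ for $\varphi\in C_c^\infty(B_1)$. Consequently,
$$
\langle\cL^{z,r}\varphi,\varphi\rangle\ge\La^{-1}\|\nabla_Z\varphi\|_{L^2}^2-C\om(r)\|\varphi\|_{\mathcal H}^2\ge C^{-1}\|\varphi\|_{\mathcal H}^2,
$$
where $\mathcal H$ is the Hilbert space of functions $u\in L^2(B_1)$ with $\nabla_Zu\in L^2(B_1)$.

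We use the following lemma of Lions \cite[Ch.~III]{Li}. Let $\mathcal D$ be a subspace of a Hilbert space $\mathcal H$, and let $\mathfrak a$ be bilinear on $\mathcal H\times\mathcal D$, continuous in its first argument, with $\mathfrak a(\varphi,\varphi)\ge C^{-1}\|\varphi\|^2$ on $\mathcal D$. Then each bounded linear form $l$ on $\mathcal D$ equals $\mathfrak a(u,\cdot)$ for some $u$ with $\|u\|\le C\|l\|$. With $\mathcal D=C_c^\infty(B_1)$, this provides a solution $u_1$ of \eqref{Zoom} with $\|u_1\|_{\mathcal H}\le Cr^\beta\mathcal M$.

We conclude by Campanato's method. Set $E(r)=\min_{k\in\bR}\|f\circ\Phi_{z,r}-k\|_{L^2(B_1)}$. Applying \eqref{Decay} to $f\circ\Phi_{z,r}-k-u_1$, with the optimal $k$, we find that
$$
E(\lambda r)\le C\lambda^{\alpha_0}E(r)+C_\lambda r^\beta\mathcal M,\qquad0<\lambda\le\tfrac12 .
$$
Let $\gamma=\frac12\min(\alpha_0,\beta)$, and fix $\lambda$ with $C\lambda^{\alpha_0}\le\frac12\lambda^\gamma$. One has $E(r_1)\le C\mathcal M$, and $E(\tau r)\le C_\lambda E(r)$ for $\lambda\le\tau\le1$. Iterating, we get $E(r)\le Cr^\gamma\mathcal M$ for all $r\le r_1$.

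Now $|S_{r/2}f(z)-S_rf(z)|\le CE(r)$. Hence $S_{2^{-j}r_1}f$ converges at every point of $U'$, and its limit is a representative of $f$. This representative satisfies $|f(z)|\le C\mathcal M$ and $\|f\circ\Phi_{z,r}-f(z)\|_{L^2(B_1)}\le Cr^\gamma\mathcal M$. Since $B_3\subset\delta_3B_1$, the last bound also holds on $B_3$ for $r\le r_1/3$.

Let $z,z'\in U'$ with $|z-z'|=c_0r^s$ and $r\le r_1/3$. Lemma \ref{L-Av}(b), with $a=z$, $a'=z'$ and $u=f-f(z)$, gives
$$
|B_1|\,|f(z')-f(z)|\le\int_{B_1}|f\circ\Phi_{z',r}-f(z')|+C\int_{B_3}|f\circ\Phi_{z,r}-f(z)|\le Cr^\gamma\mathcal M .
$$
Covering $K$ by finitely many balls $U'$ proves Theorem \ref{T-Holder}, with $\sigma=\gamma/s$. \qed

\section{The Harnack Inequality}

Let $\cA(z_0)$ be the set of endpoints of the admissible paths in $\Om$ starting from $z_0$. The form of the next statement comes from Bony \cite{Bo} for smooth operators, and from \cite{AEP} for \eqref{FP} with $b=v$.

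\begin{Thm}\label{T-Harnack}
Assume \eqref{H} and \eqref{CondA}. Let $z_0\in\Om$, and let $K\subset\Om$ be a compact subset of the interior of $\overline{\cA(z_0)}$. Every nonnegative solution of $\cL f=0$ on $\Om$ satisfies
$$
\sup_Kf\le Cf(z_0),
$$
where $C$ depends only on $X$, $\Om$, $z_0$, $K$ and $\La$.
\end{Thm}

\begin{proof}
By Theorem \ref{T-Holder}, $f$ is continuous. Choose an open set $O\supset K$ whose closure is a compact subset of $\Om$ and of the interior of $\overline{\cA(z_0)}$. Covering $\overline O$ by finitely many balls $U'$, we may use the maps $\Phi_{z,r}$ for $z\in\overline O$, with uniform constants.

\emph{Step 1: fixed balls.} For $z_1\in\cA(z_0)$ and $B(z_1,t)\Subset\Om$, there is $\theta>0$, independent of $f$, $A$ and $c$, such that
\begin{equation}\label{Far}
f(z_0)\ge\theta\inf_{B(z_1,t)}f .
\end{equation}
Otherwise, there are solutions with $f_j\ge1$ on $B(z_1,t)$ and $f_j(z_0)<\epsilon_j\to0$. Apply Lemma \ref{L-Log} with $X^j=X$. By (b), $W=0$ a.e. on $B(z_1,t)$. By (a), $W=0$ a.e. near $z_0$. This contradicts (c).

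\emph{Step 2: small balls.} Fix a ball $P\Subset O_1$, and set $\iota(r)=\inf_{\Phi_{z,r}(P)}f$ for $z\in\overline O$. Apply Lemma \ref{L-Pos} to $f\circ\Phi_{z,r}$, with the pair $(O_1,\delta_{1/2}O_1)$, the compact set $\overline P$ and $\mu=|\delta_{1/2}P|$. It gives $\iota(r)\ge\theta\iota(r/2)$ for all $r\le r_2$, if $r_2$ is small. Since $\Phi_{z,r}(P)\subset B(z,Cr)$, there is $\gamma_1>0$ such that $\iota(r_2)\ge C^{-1}t^{\gamma_1}\inf_{B(z,t)}f$ for all small $t$.

By Lemma \ref{L-Av}(a), $\Phi_{z,r_2}(P)$ contains a ball of radius $2t_2$ independent of $z$. If $r_2$ is small, its center lies in a fixed compact subset of $\Om\cap\overline{\cA(z_0)}$. Cover that set by finitely many balls of radius $t_2$ centered in $\cA(z_0)$. One of them is contained in $\Phi_{z,r_2}(P)$. Hence \eqref{Far} yields
\begin{equation}\label{Poly}
f(z_0)\ge C^{-1}t^{\gamma_1}\inf_{B(z,t)}f\quad\hbox{for }z\in\overline O\hbox{ and }t\hbox{ small}.
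\end{equation}

\emph{Step 3: conclusion.} We use the device of Krylov and Safonov \cite{KS}. Let $z\in O$ maximize $\operatorname{dist}(\cdot,\d O)^{s\gamma_1}f$ on $\overline O$, and put $\ell=\operatorname{dist}(z,\d O)$. Then $f\le2^{s\gamma_1}f(z)$ on $B(z,\ell/2)$. This ball contains $\Phi_{z,r}(B_1)$ for $r=\ell/C$. By \eqref{Decay}, one has $f\ge\frac12f(z)$ on $\Phi_{z,\lambda r}(B_1)$ for some fixed $\lambda$. The latter set contains $B(z,\ell^s/C)$, by Lemma \ref{L-Av}(a). Now \eqref{Poly} gives
$$
Cf(z_0)\ge\ell^{s\gamma_1}f(z)\ge\operatorname{dist}(K,\d O)^{s\gamma_1}\sup_Kf .\qedhere
$$
\end{proof}

\section{Sharpness, and the Kinetic Case}

\subsection{Necessity of the Bracket Condition}

\begin{Thm}\label{T-Iff}
Let $X_0,\dots,X_m$ be $C^\infty$ near $z_0$. The following are equivalent.

\noindent(i) The Lie algebra $\mathfrak L$ generated by the $X_i$ has rank $n$ at $z_0$.

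\noindent(ii) For all $\La$ and all $A,c$ satisfying \eqref{CondA}, every solution of $\cL f=g$ near $z_0$ with $g$ bounded is H\"older continuous in some neighborhood of $z_0$.
\end{Thm}

\begin{proof}
If (i) holds, then \eqref{H} holds near $z_0$ for some $s$, and Theorem \ref{T-Holder} gives (ii).

Assume instead that $\mathfrak L(z_0)$ has a basis $V_1(z_0),\dots,V_k(z_0)$, with $V_j\in\mathfrak L$ and $k<n$. For small $y\in\bR^k$, put $W=\sum y_jV_j$. The points $e^W(z_0)$ form a $k$-dimensional submanifold $\Sigma$, a formal version of Nagano's leaf \cite{Na}. Pull back the vectors $X_i(e^W(z_0))$ and $\d_{y_j}e^W(z_0)$ by the differential of the flow $e^W$ at $z_0$. By \eqref{Var}, the resulting vectors have Taylor series in $y$ with all coefficients in $\mathfrak L(z_0)$. At $y=0$, those of the second kind form a basis of $\mathfrak L(z_0)$. Therefore $X_i(e^W(z_0))$ is within $O(|y|^l)$ of the tangent space of $\Sigma$, for every $l$.

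Choose coordinates $(z',z'')$ centered at $z_0$ in which $\Sigma=\{z''=0\}$. The $z''$-components of $X_i(z',0)$ then vanish to infinite order at $z'=0$. Thus, for each $l\ge1$, the fields $rX_i$ expressed in the variables $(z'/r,z''/r^l)$ stay bounded in $C^1$ on the unit ball as $r\to0$.

Let $\zeta$ be a test function on the unit ball with $0\le\zeta\le1=\zeta(0)$. Take $A=I$ and $c=0$. The function $f_l=r_l^3\zeta(z'/r_l,z''/r_l^l)$ satisfies $|f_l|+|\nabla_Xf_l|+|\cL f_l|\le C_lr_l$. Choose $r_l\to0$ with $C_lr_l\le2^{-l}$. Then $f=\sum f_l$ is a continuous solution with a bounded source term. Each $f_l$ is maximal at $0$, so that $f(0)-f(0,r_l^le)\ge r_l^3$ for any unit vector $e$. Hence $f$ is not H\"older continuous at $z_0$, with any exponent.
\end{proof}

\subsection{Degenerate Transport Operators}

The classical averaging lemmas \cite{GLPS} for $b=b(v)$, defined on an open set $\mathcal V\subset\bR^N$, assume that for some $\alpha\in(0,1]$,
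\begin{equation}\label{ND}
|\{v\in\mathcal V:|\tau+b(v)\cdot e|\le\epsilon\}|\le C\epsilon^\alpha\quad\hbox{for all }\tau\in\bR,\ |e|=1,\ \epsilon>0 .
\end{equation}

\begin{Cor}\label{C-Kin}
Let $k\ge1$, and assume one of the following.

\noindent(a) $b=b(t,x,v)$ is $C^k$, and the vectors $\d_v^Jb$, for multi-indices $J$ of length between $1$ and $k$, span $\bR^d$ at each point.

\noindent(b) $b=b(v)$ is $C^k$ and satisfies \eqref{ND} with $\alpha k\ge N$.

\noindent Then Theorems \ref{T-Holder} and \ref{T-Harnack} apply to \eqref{FP}, with $s=k+2$ and $Q\le N+2+(k+2)d$.
\end{Cor}

\begin{proof}
Take $X_0=\d_t+b\cdot\nabla_x$ and $X_i=\d_{v_i}$. The fields $\d_v^Jb\cdot\nabla_x$ in (a) are brackets of weight at most $k+2$, so that (a) implies \eqref{H}. Suppose that (b) holds and that the spanning condition fails at $v_0$. Then $(b(v)-b(v_0))\cdot e=o(|v-v_0|^k)$ for some unit vector $e$. By \eqref{ND}, $r^N=o(r^{\alpha k})$ as $r\to0$, which is absurd.
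\end{proof}

For $k=1$ and $d=N$, case (a) contains the interior H\"older estimates of \cite{GV,Zhu}, with any $q>2N+1=Q/2$. This range is optimal already for $b=v$ and $A=I$. Indeed, let $\zeta\ge0$ be a test function equal to $1$ near $0$. The function $f=\sum_{j\ge1}j^{-1}\zeta(4^jt,8^jx,2^jv)$ is unbounded, while $\nabla_vf\in L^2$ and $\cL f\in L^{2N+1}$.

Some regularity of $b$ is needed in (b), even when the distribution of its values is the same as for $b(v)=v$.

\begin{Prop}
Let $d=N=1$ and $\mathcal V=(-1,1)$. There is a continuous, measure preserving map $b:\mathcal V\to\mathcal V$ such that \eqref{FP}, with $A=1$ and some bounded $g$, has a solution which is not locally H\"older continuous. This map satisfies \eqref{ND} with $\alpha=1$.
\end{Prop}

\begin{proof}
Set $\ell_j=2^{-j}$, $I_j=[\ell_j,2\ell_j]$ and $n_j=3^{j^2}$ for $j\ge1$. Let $b(v)=v$ for $v\le0$. On $I_j$, let $b$ be the continuous zigzag which fixes the endpoints and consists of $n_j$ affine pieces of equal length, each onto $I_j$. Up to removing the countably many points where it equals $1$, this map sends $\mathcal V$ into itself; we lower its peaks to lie in $\mathcal V$ by replacing it with the identity on $I_1$, and consider only $j\ge2$ from now on. The resulting $b$ is continuous and measure preserving.

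Let $b_j$ be the midpoint of $I_j$. On $I_j$, the function $b-b_j$ is the restriction of a function with period $2\ell_j/n_j$ and mean zero. Hence there is a real function $\beta_j$ on $I_j$ with $\beta_j''=b-b_j$ and $n_j^2|\beta_j|+n_j|\beta_j'|\le C\ell_j^2$. Let $\zeta_j$ be a cutoff function inside $I_j$, with $\zeta_j(b_j)=1$ and $|\zeta_j^{(l)}|\le C\ell_j^{-l}$ for $l\le2$. Define
$$
u_j=\zeta_j(v)\big(1+in_j\beta_j(v)\big)e^{in_j(x-b_jt)} .
$$
The two terms $\pm in_j(b-b_j)\zeta_j$ cancel in the computation of $(\d_t+b\d_x-\d_v^2)u_j$, and we are left with
$$
|(\d_t+b\d_x-\d_v^2)u_j|=\big|n_j^2(b-b_j)\beta_j\zeta_j+\zeta_j''(1+in_j\beta_j)+2in_j\zeta_j'\beta_j'\big|\le C\ell_j^{-2}.
$$
The $u_j$ have disjoint supports. Therefore $f=\sum_{j\ge2}\ell_j^2\operatorname{Re}u_j$ solves \eqref{FP} with $g$ and $\d_vf$ bounded. But $x\mapsto f(t,x,b_j)$ is a sinusoid with amplitude at least $4^{-j}$ and period $2\pi3^{-j^2}$. Hence $f$ is not H\"older continuous near any point where $v=0$.
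\end{proof}

We have not settled the intermediate case: we do not know whether \eqref{ND} implies H\"older regularity when $b$ is H\"older continuous, or of class $C^k$ with $k<N/\alpha$, and the brackets do not span.

\end{document}
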